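\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bbC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Szeg\H o asymptotics for arbitrary Jordan arcs and continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $K$ be any continuum in the plane, for instance a Jordan arc of infinite length or of positive area, and let $\Phi$ be its exterior conformal map. Let $p_n$ be the orthonormal polynomials of a measure on $K$ which satisfies the Szeg\H o condition with respect to harmonic measure and has an arbitrary singular part. We prove that $p_{n+1}/p_n\to\Phi$, and that $p_n/\Phi^n$ is asymptotic to the outer function with boundary modulus $(fh_n)^{-1/2}$, where $f$ is the density of the measure. The factor $h_n$ is explicit at the boundary points where $\Phi^{-1}$ is conformal, and lies between $1$ and an absolute constant elsewhere. Asymptotics of the Christoffel functions follow. One part of the classical theory does not survive: on a generic Jordan arc, the singular part of the measure can change the asymptotics.
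\end{abstract}

\section{Introduction}
This paper concerns orthogonal polynomials on sets without any smoothness. For a finite positive measure $\mu$ with compact support and $z_0\in\bbC$, the \emph{Christoffel function} is
\[
\lambda_n(\mu,z_0)=\inf\Big\{\int|P|^2d\mu:\ \deg P\le n,\ P(z_0)=1\Big\}.
\]
For $z_0=\infty$ the infimum runs over monic polynomials of degree $n$. If the support is infinite, we write $p_n=p_n(\mu)$ for the orthonormal polynomials with positive leading coefficients, and
\[
q_n(z)=\int\frac{\overline{p_n(x)}}{z-x}\,d\mu(x)
\]
for the functions of the second kind.

On the unit circle, Szeg\H o's theory \cite{OPUC} describes $p_n$ and $\lambda_n$ outside the disc through the outer function of the density of $\mu$. The singular part plays no role. Widom \cite{Wid69} carried the theory over to absolutely continuous measures on $C^{2+}$ curves and arcs. Arbitrary measures and arbitrary exterior points $z_0$ were treated by Buchecker, Eichinger and Zinchenko \cite{BEZ25} on $C^{1+}$ Jordan regions, and by Buchecker \cite{Buc25} on $C^{1+}$ Jordan arcs. The Chebyshev problem on analytic arcs has since been solved in \cite{BERW26}. These works use the behavior of Faber polynomials on the boundary, and this is where they need smoothness.

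For rough sets, the available results are estimates. The Szeg\H o lower bound for $\lambda_n$ holds on every compact set of positive capacity \cite{AZ20,BEZ25}. Andrievskii showed that the $n$-th Chebyshev norm is $O(\capa(K)^n)$ on quasiconformal arcs and curves \cite{And17}, and $O(\capa(K)^n\log n)$ on general continua \cite{And16}. We know of no earlier result that gives even the convergence of $p_{n+1}/p_n$ for the harmonic measure of the von Koch arc. We prove such asymptotics for the whole Szeg\H o class on every continuum.

By a \emph{continuum} we mean a compact connected set $K\subset\bbC$ with more than one point such that $\Omega=\overline{\bbC}\setminus K$ is connected. Measures on closed curves are included by filling in the curve. Let $\Phi$ map $\Omega$ conformally onto $\{|w|>1\}\cup\{\infty\}$ with $\Phi(\infty)=\infty$ and $\Phi'(\infty)=1/\capa(K)>0$, and put $\Psi=\Phi^{-1}$. Let $m$ be normalized Lebesgue measure on the unit circle $\T$. We denote the harmonic measure of $\Omega$ at $z_0$ by $\omega_{z_0}$. Thus $\omega=\omega_\infty$ is the push-forward $\Psi_*m$ under the nontangential boundary values of $\Psi$. A function on $K$ is also regarded as a function on $\T$, by composition with $\Psi$.

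A finite positive measure $\mu=f\,d\omega+\mu_s$ on $K$, with $\mu_s\perp\omega$, satisfies the \emph{Szeg\H o condition} if
\[
\int\log f\,d\omega>-\infty .
\]
For $k\ge0$ with $\log k\in L^1(m)$, let $R_k$ be the outer function in $\Omega$ with $|R_k\circ\Psi|=k$ on $\T$ and $R_k(\infty)>0$.

Let $\cC\subset\T$ be the set where $\Psi'$ has a finite nonzero nontangential limit, and let $\cT=\T\setminus\cC$. Up to a null set, $\cT$ is the set of twist points. By theorems of McMillan, Makarov and Pommerenke (see \cite{Pom86} and \cite[Chapter 6]{Pom92}),
\begin{equation}\label{eq:MMP}
\Psi_*(m|_\cC)=\rho\,|dz|\quad\text{for some density }\rho,\qquad
\Psi_*(m|_\cT)\ \text{is carried by a Borel set $N\subset\partial K$ of zero length}.
\end{equation}
Here length, and $|dz|$, mean one-dimensional Hausdorff measure. Put $h=2\pi\rho|\Psi'|$ on $\cC$ and $h=1$ on $\cT$.

\begin{theorem}\label{thm1}
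There is an absolute constant $C_0$ with the following property. Let $K$ be a continuum and let $\mu=f\,d\omega+\mu_s$ be a measure on $K$ satisfying the Szeg\H o condition. Then $\log h\in L^1(m)$, and there are functions $h_n$ on $\T$ with
\begin{equation}\label{eq:hn}
h_n=h\ \text{ on }\cC,\qquad 1\le h_n\le C_0\ \text{ on }\cT,
\end{equation}
such that, locally uniformly in $\Omega$,
\begin{gather}
p_n=\Phi^n\,R_{fh_n}^{-1/2}\,(1+o(1)),\label{eq:strong}\\
\frac{p_{n+1}}{\Phi\,p_n}\to1,\qquad \frac{\Phi}{\Phi'}\,p_nq_n\to1 .\label{eq:ratio}
\end{gather}
Moreover, for every continuous $v:K\to(0,\infty)$, locally uniformly in $\Omega$,
\begin{equation}\label{eq:rel}
\frac{p_n(v\mu)}{p_n(\mu)}\to R_v^{-1/2}.
\end{equation}
\end{theorem}

In particular, the zeros of $p_n$ accumulate only on $K$. The limits \eqref{eq:ratio} and \eqref{eq:rel} have the same form for every continuum as for the disc. For the Christoffel function we use the \emph{Widom factors}
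\[
W_{2,n}(\mu,z_0)^2=|\Phi(z_0)|^{2n}\lambda_n(\mu,z_0),\qquad W_{2,n}(\mu,\infty)^2=\capa(K)^{-2n}\lambda_n(\mu,\infty).
\]

\begin{corollary}\label{cor2}
Let $\mu=f\,d\omega+\mu_s$ be a finite positive measure on a continuum $K$ and let $z_0\in\Omega$. If the Szeg\H o condition fails, then $W_{2,n}(\mu,z_0)\to0$. If it holds, then with $h_n$ and $v$ as above,
\begin{gather}
W_{2,n}(\mu,z_0)^2=\big(1-|\Phi(z_0)|^{-2}\big)\,|R_{fh_n}(z_0)|+o(1),\label{eq:W}\\
\frac{W_{2,n+1}(\mu,z_0)}{W_{2,n}(\mu,z_0)}\to1,\qquad
\frac{\lambda_n(v\mu,z_0)}{\lambda_n(\mu,z_0)}\to\exp\int\log v\,d\omega_{z_0}.\label{eq:W2}
\end{gather}
Furthermore, for every polynomial $Q$ and every integer $j$,
\begin{equation}\label{eq:toep}
\int Q\,p_{n+j}\,\overline{p_n}\,d\mu\to\int_\T Q(\Psi(u))\,u^j\,dm(u).
\end{equation}
\end{corollary}

With $Q(z)=z$, \eqref{eq:toep} says that the Hessenberg matrix of $\mu$ is asymptotically Toeplitz with symbol $\Psi$; see \cite{Sim14} for the relation of this property to ratio asymptotics. On any Jordan arc, \eqref{eq:toep} and Lavrentiev's theorem give $|p_n|^2d\mu\to d\omega$ weakly.

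If $\omega$ is absolutely continuous with respect to length, then $m(\cT)=0$. So $h_n=h$, and \eqref{eq:strong} and \eqref{eq:W} give explicit limits that do not involve $\mu_s$. For $C^{1+}$ arcs these are the limits found in \cite{Buc25}. On $\cT$ we give no formula for $h_n$. One might expect that $h_n$ can at least be chosen to depend on $K$ and $n$ only, so that $\lambda_n(\mu,\infty)/\lambda_n(\omega,\infty)\to\exp\int\log f\,d\omega$ for all $\mu$. This is false.

\begin{theorem}\label{thm3}
In the space of injective continuous maps $[0,1]\to\bbC$ with the uniform metric, there is a dense $G_\delta$ set of Jordan arcs $\Gamma$ with the following properties. There is a finite measure $\sigma$, consisting of countably many point masses on $\Gamma$, such that
\[
\limsup_{n\to\infty}\frac{\lambda_n(\omega+\sigma,\infty)}{\lambda_n(\omega,\infty)}>1 .
\]
There is also $v\in L^1(\omega)$ with $v\ge1$ and $\limsup_n\lambda_n(v\omega,\infty)/\lambda_n(\omega,\infty)>\exp\int\log v\,d\omega$.
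\end{theorem}

The proof of Theorem \ref{thm1} constructs no near-extremal polynomials. We show that every limit of $p_nq_n\Phi/\Phi'$ belongs to the Hardy space $H^1$ and has nonnegative boundary values, and is therefore constant. The pairing of $p_n$ with $q_n$ is modeled on Widom's dual extremal problem \cite{Wid69} and on the reflectionless property of right limits of Jacobi matrices \cite{Rem11}. On $\cC$, positivity comes from a local computation. On $\cT$ it comes from the mutual singularity of harmonic measures, as in the work of Bishop, Carleson, Garnett and Jones \cite{BCGJ89}.

Section 2 contains the estimates, the boundary analysis and the construction behind Theorem \ref{thm3}. The theorems are deduced in Section 3.

\section{Estimates}
Up to and including Proposition \ref{prop:cone} we rescale so that $\capa(K)=1$. Then $2\le\operatorname{diam}K\le4$. Unless stated otherwise, $c$, $C$ and the constants in $\asymp$ are positive and absolute. We write $D(z,r)$ for closed discs and $d(\zeta)=\dist(\zeta,K)$. Let $g=\log|\Phi|$ be the Green function, extended by $0$ to $K$. Hardy spaces refer to $\{|w|>1\}\cup\{\infty\}$. Koebe's theorem gives
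\begin{equation}\label{eq:koebe}
\tfrac14(|w|-1)|\Psi'(w)|\le d(\Psi(w))\le4(|w|-1)|\Psi'(w)| .
\end{equation}
Together with the standard growth and distortion bounds for $\Psi$, this yields
\begin{equation}\label{eq:range}
c\,g(\zeta)^2\le|\zeta-z|\le C\qquad(z\in K,\ g(\zeta)\le1).
\end{equation}

Our first goal is a bound for Cauchy transforms of measures that annihilate many polynomials. We start with a version of Dzyadyk's polynomial kernels \cite{DS08}.

\begin{lemma}\label{lem:peak}
If $0<g(\zeta)\le1$, there is a polynomial $k_\zeta$ of degree at most $1/g(\zeta)$ with $k_\zeta(\zeta)=1$ and $|k_\zeta(z)|\le C\,d(\zeta)/|z-\zeta|$ for $z\in K$.
\end{lemma}
\begin{proof}
Put $t=g(\zeta)$, $w=\Phi(\zeta)$ and $\zeta_s=\Psi(we^{is})$ for $|s|\le\pi$. For $z\in K$, \eqref{eq:koebe} bounds the derivative of $\log(\Psi-z)$ at a point $w'$ by $4/(|w'|-1)$. Integrate from $w$ radially out to modulus $|w|+|s|$, then along the circle, and radially back to $we^{is}$. This shows that $|\zeta_s-z|/|\zeta-z|$ and its reciprocal are at most $C(1+|s|/t)^8$. Choosing $z$ nearest to $\zeta$ gives $|\zeta_s-\zeta|\le C(1+|s|/t)^8d(\zeta)$. Hence
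\begin{equation}\label{eq:dist}
\Big|\frac{\zeta_s-\zeta}{\zeta_s-z}\Big|\le C(1+|s|/t)^{16}\frac{d(\zeta)}{|\zeta-z|},\qquad z\in K.
\end{equation}

Let $\ell=\lfloor1/(9t)\rfloor+1$, and let $J(s)$ be $(\sin(\ell s/2)/\sin(s/2))^{18}$ normalized to have integral $1$ over $[-\pi,\pi]$. This trigonometric polynomial has degree at most $1/t$ and satisfies $J(s)\le C\ell(1+\ell|s|)^{-18}$. For $z\in K$ we have $1/(\Psi(w)-z)=\sum_{j\ge1}a_j(z)w^{-j}$ with polynomials $a_j$ of degree $j-1$. So $\int J(s)(\zeta_s-z)^{-1}ds$ agrees on $K$ with a polynomial $Q(z)$ of degree at most $1/t-1$. Put $k_\zeta(z)=1-(\zeta-z)Q(z)$. On $K$,
\[
k_\zeta(z)=\int_{-\pi}^{\pi}J(s)\frac{\zeta_s-\zeta}{\zeta_s-z}\,ds,
\]
and the bound follows from \eqref{eq:dist}.
\end{proof}

A level curve of $g$ can pass near one point of $K$ at many different scales. The next lemma limits the effect of this. For a probability measure $\sigma$ on $K$ let
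\[
V_\sigma(\xi)=\int\Big(\frac{d(\xi)}{|\xi-z|}\Big)^3d\sigma(z).
\]

\begin{lemma}\label{lem:count}
Let $s>0$, and let $X\subset\{s\le g\le1\}$ be a finite set whose points have mutual hyperbolic distances at least $c_1$ in $\Omega$. Then, with $C$ depending only on $c_1$,
\[
s\cdot\#\{\xi\in X:V_\sigma(\xi)>\lambda s\}\le C\,\frac{\log\lambda}{\lambda},\qquad\lambda\ge2 .
\]
By scaling, this holds for continua of any capacity.
\end{lemma}
\begin{proof}
Fix $z\in K$ and put $M(r)=\max_{D(z,r)}g$. We need two consequences of Beurling's projection theorem \cite[Chapter III]{GM05}:
\begin{equation}\label{eq:beur}
M(r)\le C(r/r')^{1/2}M(r')\quad(r<r'\le1),\qquad M(r)\le C\,\omega(D(z,3r))\quad(r\le C).
\end{equation}
The first holds because $K$ joins $z$ to $\partial D(z,r')$. For the second, take $\eta\in D(z,r)\cap\Omega$. Then $D(\eta,2d(\eta))\subset D(z,3r)$ and $\omega_\eta(D(\eta,2d(\eta)))\ge c$, while the Poisson formula gives $\omega_\eta\le C\omega/g(\eta)$.

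For $A\ge2$ let $X_A=\{\xi\in X:V_\omega(\xi)\le As\}$. We claim that
\begin{equation}\label{eq:sum}
\sum_{\xi\in X_A}\Big(\frac{d(\xi)}{|\xi-z|}\Big)^3\le C\log A .
\end{equation}
Group the points of $X_A$ by the dyadic number $r\le C$ and the integer $i\ge0$ for which
\[
r/2<|\xi-z|\le r,\qquad 2^{-i-1}r<d(\xi)\le2^{-i}r .
\]
The discs $D(\xi,c\,d(\xi))$ are disjoint for small $c=c(c_1)$. So a group has at most $C4^i$ points and contributes at most $C2^{-i}$. If the group contains a point $\xi$, then
\[
s\le M(r)\le C\omega(D(z,3r))\le C8^iV_\omega(\xi)\le C8^iAs .
\]
By the first inequality in \eqref{eq:beur}, for each $i$ this is possible for at most $C(i+\log A)$ values of $r$. Summation over $i$ gives \eqref{eq:sum}.

Integrating \eqref{eq:sum} in $z$ shows that both $\sum_{X_A}V_\omega$ and $\sum_{X_A}V_\sigma$ are at most $C\log A$. The first bound, with $A=2^{k+1}\lambda$, gives
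\[
s\cdot\#(X\setminus X_\lambda)\le\sum_{k\ge0}\frac{C\log(2^{k+1}\lambda)}{2^k\lambda}\le C\frac{\log\lambda}\lambda .
\]
The second, with $A=\lambda$, gives the same estimate for the points of $X_\lambda$ at which $V_\sigma>\lambda s$.
\end{proof}

\begin{proposition}\label{prop:main}
There is an absolute constant $B$ such that the following holds. Let $\sigma$ be a complex measure on $K$ that annihilates all polynomials of degree less than $n$, and let $\widehat\sigma(\zeta)=\int(\zeta-z)^{-1}d\sigma(z)$. Then
\begin{equation}\label{eq:main}
|\Phi(\zeta)^n\widehat\sigma(\zeta)|\le C\int\frac{d(\zeta)}{|z-\zeta|^2}\,d|\sigma|(z),\qquad \frac Bn\le g(\zeta)\le1 .
\end{equation}
\end{proposition}
\begin{proof}
If $\deg Q\le n$ and $Q(\xi)=1$, then $(Q(z)-1)/(\xi-z)$ is a polynomial of degree less than $n$. Therefore
\begin{equation}\label{eq:insert}
\widehat\sigma(\xi)=\int\frac{Q(z)}{\xi-z}\,d\sigma(z).
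\end{equation}

1. Step: We show that there is an absolute constant $B_1\ge6$ such that
\begin{equation}\label{eq:step1}
|\Phi(\zeta)^n\widehat\sigma(\zeta)|\le C\|\sigma\|/d(\zeta)\qquad\text{if }\ B_1/n\le y:=g(\zeta)\le1 .
\end{equation}
Assume $\|\sigma\|=1$ and put $t=4/n$ and $w_0=\Phi(\zeta)$. The function $E(w)=w^{n+1}\Psi'(w)\widehat\sigma(\Psi(w))$ is holomorphic for $|w|>1$, including $\infty$. Let $\Pi(u)$, $u\in\T$, be the Poisson kernel of the point $e^{-t}w_0$. For large $B_1$ we have $\Pi(u)\asymp y/(y+|\arg(u/w_0)|)^2$.

We apply Lemma \ref{lem:count} to the image $K^*$ of $K$ under $z\mapsto z^*=1/(z-\zeta)$ and to the image of $|\sigma|$. Denote the corresponding functions by $g^*$, $d^*$, $V^*$. Let $w=e^tu$ and $\xi=\Psi(w)$. Then
\[
g^*(\xi^*)=\frac12\log\Big(1+\frac{(|w|^2-1)(|w_0|^2-1)}{|w-w_0|^2}\Big).
\]
For large $B_1$ this is at most $1$ and comparable to $t\,\Pi(u)$. By \eqref{eq:koebe} for $K$ and $K^*$, and the invariance of the hyperbolic metric, $d^*(\xi^*)\asymp d(\xi)/|\xi-\zeta|^2$. Thus
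\[
\frac{d^*(\xi^*)}{|\xi^*-z^*|}\asymp\frac{d(\xi)}{|\xi-z|}\,\frac{|z-\zeta|}{|\xi-\zeta|},\qquad z\in K.
\]
Use \eqref{eq:insert} with $Q(z)=k_\xi(z)^2(z-\zeta)^3/(\xi-\zeta)^3$, which has degree at most $n/2+3\le n$. We get $d(\xi)|\widehat\sigma(\xi)|\le CV^*(\xi^*)$, and hence by \eqref{eq:koebe}
\begin{equation}\label{eq:EY}
|E(e^tu)|\le C\,\Pi(u)\,Y(u),\qquad Y(u):=V^*(\xi^*)/g^*(\xi^*).
\end{equation}

For $k\ge0$ let $T_k=\{2^{-k-1}<\Pi/\max\Pi\le2^{-k}\}$. Then $\int_{T_k}\Pi\,dm\le C2^{-k/2}$. There is $s_k>0$ such that $g^*(\xi^*)\ge s_k$ and $\Pi(u)/n\le Cs_k$ for $u\in T_k$. For each $u$, the $n$ points $e^tue^{2\pi ij/n}$ are hyperbolically separated by an absolute constant. Apply Lemma \ref{lem:count} to the images of those with $ue^{2\pi ij/n}\in T_k$, and average over $u$. This gives
\[
\int_{T_k\cap\{Y>\lambda\}}\Pi\,dm\le C\min\Big(2^{-k/2},\frac{\log\lambda}{\lambda}\Big),\qquad\lambda\ge2 .
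\]
The sum over $k$ is at most $C\lambda^{-1}\log^2\lambda$, so $\int\log^+Y\,\Pi\,dm\le C$. By subharmonicity, \eqref{eq:EY} and $\Pi\le C/y$,
\[
\log|E(w_0)|\le\int\log|E(e^tu)|\,\Pi(u)\,dm(u)\le C+\log(1/y).
\]
Since $y|\Psi'(w_0)|\asymp d(\zeta)$, this proves \eqref{eq:step1}.

2. Step: Put $B=2B_1$. Then $\ell=\deg k_\zeta\le1/g(\zeta)\le n/2$ and $|\Phi(\zeta)|^\ell\le e$. The measure $k_\zeta\sigma$ annihilates the polynomials of degree less than $n-\ell$. By \eqref{eq:insert}, its Cauchy transform at $\zeta$ is $\widehat\sigma(\zeta)$. Applying \eqref{eq:step1} to this measure gives \eqref{eq:main}.
\end{proof}

We do not try to bound the integral of \eqref{eq:main} over a single level curve. After passing to the limit in $n$, we can average over all levels.

\begin{corollary}\label{cor:H1}
Let $\sigma_n$ be as in Proposition \ref{prop:main}, and let $|\sigma_n|\to\sigma$ weakly along a subsequence. Along it, the functions $E_n=w^{n+1}\Psi'\cdot\widehat\sigma_n\circ\Psi$ are locally bounded. Every limit $E$ belongs to $H^1$ and satisfies $\Psi_*(|E|\,m)\le C\sigma$.
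\end{corollary}
\begin{proof}
Local boundedness follows from \eqref{eq:main} and the maximum principle. In the limit, \eqref{eq:main} and \eqref{eq:koebe} give
\[
|E(w)|\le C\,t\,|\Psi'(w)|^2\int\frac{d\sigma(z)}{|z-\Psi(w)|^2},\qquad 0<t=\log|w|\le1 .
\]
For continuous $\varphi\ge0$ on $\bbC$ put $I_\varphi(t)=\int|E(e^tu)|\,\varphi(\Psi(e^tu))\,dm(u)$. A change of variables and \eqref{eq:range} show that, as $\varepsilon\to0$,
\[
\int_\varepsilon^1I_\varphi(t)\frac{dt}t\le C\int\!\!\int_{c\varepsilon^2\le|\zeta-z|\le C}\frac{\varphi(\zeta)\,dA(\zeta)}{|\zeta-z|^2}\,d\sigma(z)\le\Big(C\int\varphi\,d\sigma+o(1)\Big)\log\frac1\varepsilon ,
\]
where $dA$ is area measure. Since $I_1(t)$ increases as $t\downarrow0$, it must be bounded, so $E\in H^1$. Consequently $I_\varphi(t)\to\int|E|\,\varphi\circ\Psi\,dm$ as $t\to0$, and this limit is at most $C\int\varphi\,d\sigma$.
\end{proof}

Next we show that polynomial moments determine boundary values on $\cT$. We use two known results.
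\begin{itemize}
\item[(A)] If $\omega^1,\omega^2$ are harmonic measures of two disjoint simply connected domains, then $\omega^1(D(z,r))\,\omega^2(D(z,r))\le C'r^2$ for all common boundary points $z$ and all $r>0$. Here $C'$ depends on the domains and the poles. This follows from the Ahlfors distortion estimate; see \cite{BCGJ89} and \cite[Chapters IV and VI]{GM05}.
\item[(B)] Let $U_j$ be the components of the interior of $K$, with harmonic measures $\omega^{U_j}$. A complex measure on $\partial K$ that annihilates all polynomials is absolutely continuous with respect to $\sum_j2^{-j}\omega^{U_j}$. In particular it is zero if the interior is empty. See \cite{Bis60,GW63}.
\end{itemize}
For a complex measure $\tau$, we write $d\tau/d\omega$ for the density of its absolutely continuous part.

\begin{lemma}\label{lem:twist}
Let $H\in L^1(m)$, and let $\tau$ be a complex measure on $K$ with $\int Q\,d\tau=\int(Q\circ\Psi)H\,dm$ for all polynomials $Q$. Then $H=(d\tau/d\omega)\circ\Psi$ a.e.\ on $\cT$.
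\end{lemma}
\begin{proof}
Let $N$ be the set in \eqref{eq:MMP}. In the situation of (A), the measure $\min(\omega^1,\omega^2)$ gives mass $O(r)$ to discs of radius $r$. It therefore vanishes on $N$, which means that
\begin{equation}\label{eq:sing}
\omega^1|_N\perp\omega^2 .
\end{equation}

Write $\Psi_*(Hm)=\eta\,\omega$. The measure $\tau-\eta\omega$ annihilates the polynomials. Sweep its part in each $U_j$ to $\partial U_j$. This preserves the moments, and the swept part is absolutely continuous with respect to $\omega^{U_j}$. So (B) shows that $(\tau-\eta\omega)|_{\partial K}\ll\sum2^{-j}\omega^{U_j}$. Each $U_j$ is simply connected and disjoint from $\Omega$. By \eqref{eq:sing}, $\eta=d\tau/d\omega$ holds $\omega$-a.e.\ on $N$.

It remains to prove $H=\eta\circ\Psi$ a.e.\ on $N'=\Psi^{-1}(N)$, which contains almost all of $\cT$. Let $I_1,I_2$ be complementary open arcs of $\T$. The domains $\Psi(\{ru:u\in I_i,\ 1<r<2\})$ are disjoint and simply connected, and $\Psi_*(m|_{I_i})$ is absolutely continuous with respect to the harmonic measure of the $i$-th one. By \eqref{eq:sing} there is a Borel set $A\subset N$ with $\Psi^{-1}(A)=I_1\cap N'$ up to a null set. Hence
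\[
\int_{I_1\cap N'}H\,dm=\int_A\eta\,d\omega=\int_{I_1\cap N'}\eta\circ\Psi\,dm .
\]
Since $I_1$ is arbitrary, the lemma follows.
\end{proof}

Now let $\mu=f\,d\omega+\mu_s$ satisfy the Szeg\H o condition, and put
\[
F_n(w)=w^{-n}p_n(\Psi(w)),\qquad E_n(w)=w^{n+1}\Psi'(w)\,q_n(\Psi(w)).
\]
We have $\int|F_n|^2f\,dm\le1$, so $F_n\cdot(R_f^{1/2}\circ\Psi)$ lies in the unit ball of $H^2$. Corollary \ref{cor:H1} applies to $\sigma_n=\overline{p_n}\mu$. Hence every sequence of indices has a subsequence along which
\begin{equation}\label{eq:sub}
F_n\to F,\quad E_n\to E\ \text{ locally uniformly},\qquad |p_n|\to a\ \text{ weakly in }L^2(\mu).
\end{equation}
Then $F$ is in the Smirnov class, $F_n\to F$ weakly in $L^2(f\,dm)$, and
\begin{equation}\label{eq:Ea}
E\in H^1,\qquad\Psi_*(|E|\,m)\le Ca\mu,\qquad F(\infty)E(\infty)=1 .
\end{equation}
The last identity holds because $F_n(\infty)$ is the leading coefficient of $p_n$ and $E_n(\infty)=\int z^n\overline{p_n}\,d\mu$. In the next two propositions, limits are taken along such a subsequence.

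\begin{proposition}\label{prop:twist}
Let $j\in\mathbb Z$, and let $P_n$ be polynomials of degree at most $n+j$ that are bounded in $L^2(\mu)$. Suppose that $G_n=w^{-n-j}P_n\circ\Psi\to G$ locally uniformly and $P_n\overline{p_n}\mu\to\tau$ weakly. Then $GE\in H^1$, and
\begin{equation}\label{eq:twist}
u^jG(u)E(u)=\frac{d\tau}{d\omega}(\Psi(u))\qquad\text{for a.e. }u\in\cT .
\end{equation}
Moreover, $|F|\le a$ and $|E|\le Caf$ a.e.\ on $\cT$.
\end{proposition}
\begin{proof}
As for $F$, the function $G$ is in the Smirnov class and $G_n\to G$ weakly in $L^2(f\,dm)$. We may assume $|P_n|\to b$ weakly in $L^2(\mu)$. Composition with $\Psi$ is a contraction from $L^2(\mu)$ to $L^2(f\,dm)$, so $|G_n|\to b\circ\Psi$ weakly in the latter space. Hence $|G|\le b\circ\Psi$ a.e.\ on $\T$. In the same way $|F|\le a\circ\Psi$. By \eqref{eq:Ea},
\[
\int|GE|\,dm\le C\int ab\,d\mu<\infty,
\]
and Smirnov's theorem gives $GE\in H^1$.

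For every polynomial $Q$, Cauchy's formula gives
\begin{equation}\label{eq:mom}
\int QP_n\overline{p_n}\,d\mu=\frac1{2\pi i}\oint_{|\Phi|=2}QP_nq_n\,dz=\frac1{2\pi i}\oint_{|w|=2}Q(\Psi)\,w^jG_nE_n\,\frac{dw}w .
\end{equation}
Let $n\to\infty$ and then move the contour to $\T$, which is allowed since $GE\in H^1$. Lemma \ref{lem:twist} now gives \eqref{eq:twist}. The bound for $E$ follows from \eqref{eq:Ea} and Lemma \ref{lem:twist}, applied to $H=|E|$ and the measure $\Psi_*(|E|m)$.
\end{proof}

\begin{proposition}\label{prop:cone}
We have $E=hf\,\overline F$ a.e.\ on $\cC$.
\end{proposition}
\begin{proof}
1. Step: We localize. By Egorov's theorem, almost all of $\cC$ is covered by countably many compact sets $S\subset\cC$ such that $\Psi'$ converges in the cones $\{\log|w|\ge|\arg(w/u)|\}$ uniformly for $u\in S$. Consider the Lipschitz domain
\[
\Delta=\big\{w:\log|w|>\min\big(\tfrac12,\dist_\T(w/|w|,S)\big)\big\}\cup\{\infty\},
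\]
where $\dist_\T$ is arc-length distance. From now on constants may depend on $S$ and $\mu$. The derivative $\Psi'$ is continuous and nonzero on $\overline\Delta$. Thus $\Psi$ is locally bi-Lipschitz there, and
\begin{equation}\label{eq:C1}
\Psi(w)-\Psi(u)=\Psi'(w)(w-u)(1+o(1))\quad\text{as }|w-u|\to0,
\end{equation}
uniformly for $u\in S$ and $w\in\overline\Delta$. Cutting $S$ into small pieces, we may assume $|\Psi(ru)-\Psi(u')|\asymp|ru-u'|$ for $u,u'\in S$ and $r\ge1$ close to $1$. By the Vitali covering lemma, $\sup_r\mu(D(\Psi(u),r))/r<\infty$ for a.e.\ $u\in S$. Passing to compact subsets, we may also assume that $h$ and $f$ are bounded on $S$ and that
\begin{equation}\label{eq:growth}
\mu(D(\Psi(u),r))\le Cr\qquad(u\in S,\ r>0).
\end{equation}
It suffices to prove the claim on such a set $S$. By \eqref{eq:MMP} and the definition of $h$,
\begin{equation}\label{eq:split}
\mu=\Psi_*(hf\,m|_S)+\mu_1,
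\end{equation}
where $\mu_1\ge0$ is singular with respect to length on $\Psi(S)$. In particular, $\mu_1(D(\Psi(u),r))=o(r)$ as $r\to0$ for a.e.\ $u\in S$.

2. Step: We express $E|_S$ as a weak limit. To have an integrable kernel we use the derivative of $q_n$. Put
\[
\widetilde E_n(w)=-\frac1n\,w^{n+2}\Psi'(w)^2q_n'(\Psi(w))=\frac1n\Big((n+1)E_n-wE_n'+\frac{w\Psi''}{\Psi'}E_n\Big).
\]
Let $t=2B/n$ and $U_n(w)=\widetilde E_n(e^tw)$. The second expression shows that $U_n\to E$ locally uniformly.

Let $w\in\partial\Delta$ and $y=t+\log|w|$. Then $\zeta=\Psi(e^tw)$ satisfies $d(\zeta)\asymp y$ and $|\zeta-\Psi(w)|\le Cy$. So $|z-\zeta|\asymp y+|z-\Psi(w)|$ for $z\in K$. Apply \eqref{eq:main} on a disc of radius $cy$ about $e^tw$. With Cauchy's estimate for $E_n'$, the bound $|\Psi''/\Psi'|\le C/y$ and $ny\ge1$, we obtain for large $n$
\[
|U_n(w)|\le C\int\frac{y\,|p_n(z)|\,d\mu(z)}{(y+|z-\Psi(w)|)^2}\le C\,\mathcal Mp_n(w),\qquad
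\mathcal M\varphi(w):=\sup_{r>\log|w|}\frac1r\int_{D(\Psi(w),r)}|\varphi|\,d\mu .
\]
By \eqref{eq:growth}, $\mathcal M$ is bounded from $L^\infty(\mu)$ to $L^\infty(\partial\Delta)$. The image under $\Psi$ of arc length on $\partial\Delta$ gives mass $O(r)$ to discs of radius $r$. By the Vitali lemma, $\mathcal M$ therefore maps $L^1(\mu)$ to weak $L^1(\partial\Delta)$. By interpolation, $U_n$ is bounded in $L^2(\partial\Delta)$.

The functions $U_n$ belong to the Smirnov space $E^2(\Delta)$, a closed subspace of $L^2(\partial\Delta)$ with continuous point evaluations. Hence they converge weakly to the boundary values of $E$. In particular, $U_n\to E$ weakly in $L^2(S,m)$.

3. Step: We compute this weak limit. For $u\in S$,
\[
U_n(u)=\frac{(e^tu)^{n+2}}n\int\frac{\Psi'(e^tu)^2}{(\Psi(e^tu)-z)^2}\,\overline{p_n(z)}\,d\mu(z).
\]
Insert \eqref{eq:split}. The contribution of $\mu_1$ is at most
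\[
C\Big(\int\frac{t\,|p_n|^2\,d\mu}{(t+|z-\Psi(u)|)^2}\Big)^{1/2}\Big(\int\frac{t\,d\mu_1}{(t+|z-\Psi(u)|)^2}\Big)^{1/2}.
\]
The first factor is bounded in $L^2(S,m)$ by Fubini's theorem. The second is bounded by \eqref{eq:growth} and tends to $0$ a.e. So this contribution tends to $0$ in $L^1(S,m)$.

For the remaining part put $b_n=hf\,\overline{F_n}\,1_S$. These functions converge weakly in $L^2(m)$ to $b=hf\,\overline F\,1_S$. By \eqref{eq:C1}, replacing $\Psi'(e^tu)^2/(\Psi(e^tu)-\Psi(u'))^2$ by $(e^tu-u')^{-2}$ causes an error of $L^1(S,m)$-norm $o(1)\|b_n\|_{L^1}$. Thus, up to $o(1)$ in $L^1(S,m)$, the function $U_n(u)$ equals
\[
\frac{(e^tu)^{n+2}}n\int_\T\frac{(u')^{-n}\,b_n(u')}{(e^tu-u')^2}\,dm(u')=\sum_{j\le n}\frac{n-j+1}n\,e^{jt}\,\widehat{b_n}(j)\,u^j ,
\]
where $\widehat{b_n}(j)$ are the Fourier coefficients of $b_n$. The multipliers in this sum are bounded uniformly in $n$ and $j\le n$, and tend to $1$ for each fixed $j$. The sum therefore tends weakly to $b$, and $E=b$ on $S$.
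\end{proof}

The last lemma of this section prepares Theorem \ref{thm3}. It produces curves on which all nearly extremal polynomials are large somewhere. For a continuum $K$ with harmonic measure $\omega$, let
\[
\Lambda_n(K,M)=\inf\Big\{\int|P|^2d\omega+M^{-2}\max_K|P|^2:\ P\text{ monic of degree }n\Big\}.
\]
We compare Jordan curves by the uniform distance between parametrizations.

\begin{lemma}\label{lem:curve}
Given $M$ and $n_0$, every Jordan curve can be approximated by Jordan curves whose closed interior $K$ satisfies $\Lambda_n(K,M)>1.01\,\lambda_n(\omega,\infty)$ for some $n>n_0$.
\end{lemma}
\begin{proof}
We may assume that the given curve $J_0$ is analytic. Let $G_0$ be its interior, $\Phi_0$ its exterior map and $\omega^0$ its exterior harmonic measure. Put $\varepsilon=10^{-3}$.

1. Step: We cut a narrow channel into $G_0$. Let $\varphi$ be a Riemann map of $G_0$ onto the unit disc. After composing with an automorphism, the set $Z=\varphi^{-1}(\{|w|\le\frac12\}\cup[\frac12,1])$ has diameter as small as we wish. Both $\varphi$ and $\Phi_0$ extend conformally to a neighborhood of $J_0$. Choose a smooth function $0\le\chi\le1$, compactly supported in this neighborhood and away from $Z$, with $\int\chi\,d\omega^0>0.9$. Put $\psi=\chi\Phi_0'/(2\pi i\Phi_0)$. Since $|\varphi|<1$ in $G_0$, we can fix an integer $L$ so large that for $K=\overline{G_0}$
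\begin{equation}\label{eq:stokes}
\Big|\oint_{\partial K}\psi\,dz\Big|=2\Big|\int_K\bar\partial\psi\,dA\Big|>0.9,\qquad 2(M+2)\int_K|\varphi|^L|\bar\partial\psi|\,dA<\varepsilon .
\end{equation}

Let $G_\eta=\varphi^{-1}(\{\frac12<|w|<1,\ |\arg w|>\eta\})$, with exterior map $\Phi_\eta$ and exterior harmonic measure $\omega^\eta$. For small $\eta$ its boundary is close to $J_0$, and the removed part misses $\supp\chi$. By the Carath\'eodory kernel theorem and reflection in $J_0$, we have $\Phi_\eta'\to\Phi_0'$ as $\eta\to0$, uniformly near each compact subset of $J_0\setminus Z$. In particular $\omega^\eta(\partial G_\eta\setminus J_0)\to0$.

The function $\frac12\varphi^{-L}$ is holomorphic near $\overline{G_\eta}$ and bounded by $2^L$ there. On $J_0$ it agrees with $\beta_0=\frac12(|\varphi|/\varphi)^L$. Fix $\eta$ small. By Runge's theorem there is a polynomial $Q_0$ with $\int|Q_0-\beta_0|^2d\omega^\eta<\varepsilon$.

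Next pass to the analytic level curve $J_1=\{|\Phi_\eta|=r\}$ with $r>1$ close to $1$. Let $\Phi=\Phi_\eta/r$ be its exterior map and $\omega^1$ its harmonic measure. Approximate $\beta_0$ uniformly on $J_1$ by a Laurent polynomial $\beta$ in $\Phi$. With these choices, made in this order, \eqref{eq:stokes} holds for the closed interior of $J_1$, and
\begin{gather}
\int|Q_0-\beta|^2d\omega^1<\varepsilon,\qquad|\beta|<0.6\ \text{ on }J_1,\label{eq:c1}\\
|\beta\varphi^L-\tfrac12|<\varepsilon,\qquad\max(1,|\varphi|^L)\,|\psi|<1.1\,\frac{|\Phi'|}{2\pi}\qquad\text{on }J_1\cap\supp\chi .\label{eq:c2}
\end{gather}

2. Step: We add an oscillation of frequency $n$. Put $Y_n=\Phi^n+\beta$, and work in the coordinate $w=\Phi(z)$. For large $n$ we have $|Y_n|<1$ where $|w|^n=0.3$, and $|Y_n|>1$ where $|w|^n\ge1.7$. At points in between with $|Y_n|=1$, the derivative of $\log|Y_n|$ with respect to $\log|w|$ is
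\[
n\operatorname{Re}(1-\beta/Y_n)+O(1)>0 .
\]
So these points form a radial graph. Let $J$ be the corresponding Jordan curve in the $z$-plane and $K$ its closed interior. As $n\to\infty$, $J$ tends uniformly to $J_1$. The Green function of $K$ is $\frac1n\log|Y_n|$. Hence its harmonic measure $\omega$ tends weakly to $\omega^1$, and
\[
d\omega=\frac{|Y_n'|}{2\pi n}|dz|\ge(0.4-o(1))\frac{|\Phi'|}{2\pi}|dz|\qquad\text{on }J .
\]
For large $n$, the strict inequalities \eqref{eq:stokes}--\eqref{eq:c2} remain true for $K$, $J$ and $\omega$. In particular, both $|\psi\,dz|$ and $|\varphi^L\psi\,dz|$ are at most $3\,d\omega$ on $J$.

3. Step: We compare the two infima. By homogeneity we may normalize polynomials $P$ of degree $n$ by $(P/Y_n)(\infty)=1$. Since $P/Y_n$ is holomorphic outside $K$ and $|Y_n|=1$ on $J$,
\[
\int|P|^2d\omega=1+\int|P-Y_n|^2d\omega .
\]
Let $\mathcal F_n$ be the Faber polynomial of $J_1$, that is, the polynomial part of $\Phi^n$. As $J_1$ is analytic, $\mathcal F_n-\Phi^n\to0$ uniformly near $J_1$. So $|\mathcal F_n|\le2$ on $K$. By \eqref{eq:c1}, the polynomial $P=\mathcal F_n+Q_0$ has $\int|P|^2d\omega<1+\varepsilon$ for large $n$.

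Now let $P$ be normalized with $\max_K|P|\le M$, and put $Q=P-\mathcal F_n$. Then $|Q|\le M+2$ on $K$. Stokes' formula, \eqref{eq:stokes} and \eqref{eq:c2} give
\[
\Big|\oint_JQ\varphi^L\psi\,dz\Big|<\varepsilon,\qquad\Big|\oint_J\beta\varphi^L\psi\,dz\Big|>0.45-3\varepsilon .
\]
Thus $3\int|Q-\beta|\,d\omega>0.44$. Since $P-Y_n=Q-\beta+o(1)$ on $J$, uniformly in $P$, we get $\int|P|^2d\omega>1.02$ for large $n$. If instead $\max_K|P|>M$, then $\int|P|^2d\omega+M^{-2}\max_K|P|^2>2$. As $1.02>1.01(1+\varepsilon)$, the lemma is proved.
\end{proof}

\section{Proofs}
\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
We may assume $\capa(K)=1$.

1. Step: We identify the limits in \eqref{eq:sub}. Refining the subsequence, let $|p_n|^2\mu\to\nu$ weakly. Proposition \ref{prop:twist} with $P_n=p_n$ and Proposition \ref{prop:cone} show that $FE\in H^1$ and
\[
FE=\frac{d\nu}{d\omega}\circ\Psi\ \text{ a.e. on }\cT,\qquad FE=hf|F|^2\ \text{ a.e. on }\cC .
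\]
An $H^1$ function with real boundary values is constant. By \eqref{eq:Ea},
\begin{equation}\label{eq:FE}
FE\equiv1 .
\end{equation}
Since $F_nE_n=(p_nq_n\Phi/\Phi')\circ\Psi$, this proves the second limit in \eqref{eq:ratio}.

Both $F$ and $1/F=E$ are in the Smirnov class, so $F$ is outer. Also $F(\infty)>0$. On $\cC$ we have $|F|^{-2}=hf$, which shows in particular that $\log h\in L^1(m)$. On $\cT$ we have $d\nu/d\omega=1$. Weak lower semicontinuity of $L^2$-norms gives $a^2\mu\le\nu$, so $a^2f\le1$ on $\cT$. The last assertion of Proposition \ref{prop:twist} now yields $|F|^2f\le1$ and $|E|^2\le C^2f$ there. With $C_0=C^2$,
\begin{equation}\label{eq:modF}
|F|^{-2}=hf\ \text{ on }\cC,\qquad f\le|F|^{-2}\le C_0f\ \text{ on }\cT .
\end{equation}

Thus every limit point of the normal family $p_n/\Phi^n$ has the form $R_{fk}^{-1/2}$, with $k$ satisfying \eqref{eq:hn}. So the distance from $p_n/\Phi^n$ to the set of these functions tends to zero, in a metric for locally uniform convergence. The functions in this set are bounded away from zero on each compact subset of $\Omega$, uniformly in $k$. This gives \eqref{eq:strong}.

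2. Step: We prove ratio asymptotics. Take a subsequence along which \eqref{eq:sub} holds for both $n$ and $n+1$, with $F_n\to F$ and $F_{n+1}\to\widetilde F$, and along which $p_{n+1}\overline{p_n}\mu\to\tau$. Put $\eta=(d\tau/d\omega)\circ\Psi$. Apply Proposition \ref{prop:twist} with $P_n=p_{n+1}$ and $j=1$, and again with the two polynomials interchanged and $j=-1$. By \eqref{eq:FE},
\[
u\widetilde F/F=\eta,\qquad u^{-1}F/\widetilde F=\overline\eta\qquad\text{a.e. on }\cT .
\]
Hence $|F|=|\widetilde F|$ on $\cT$. By \eqref{eq:modF} the same is true on $\cC$. Both functions are outer and positive at $\infty$, so they coincide. Therefore $F_{n+1}/F_n\to1$, which is the first limit in \eqref{eq:ratio}.

3. Step: We prove \eqref{eq:rel}. Let $\widetilde p_n=p_n(v\mu)$. Take a subsequence along which \eqref{eq:sub} holds for both $\mu$ and $v\mu$, with limits $F$ and $\widetilde F$, and along which $\widetilde p_n\overline{p_n}\mu\to\tau$. Since $v$ is continuous, $p_n\overline{\widetilde p_n}\,v\mu\to v\overline\tau$. The norms of $L^2(\mu)$ and $L^2(v\mu)$ are equivalent, so Proposition \ref{prop:twist} applies to both measures. With $\eta=(d\tau/d\omega)\circ\Psi$ it gives
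\[
\widetilde F/F=\eta,\qquad F/\widetilde F=v\,\overline\eta\qquad\text{a.e. on }\cT .
\]
Hence $|\widetilde F/F|^2=1/v$ on $\cT$, and by \eqref{eq:modF} also on $\cC$. It follows that $\widetilde F/F=R_v^{-1/2}\circ\Psi$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor2}}]
Suppose first that the Szeg\H o condition holds. For $z_0\ne\infty$ and $w_0=\Phi(z_0)$, the identity $1/\lambda_n(\mu,z_0)=\sum_{k\le n}|p_k(z_0)|^2$ reads
\[
W_{2,n}(\mu,z_0)^{-2}=\sum_{j=0}^n|w_0|^{-2j}|F_{n-j}(w_0)|^2 .
\]
By Theorem \ref{thm1}, the sequence $F_n(w_0)$ is bounded, is eventually bounded away from zero, and satisfies $F_{n-j}(w_0)/F_n(w_0)\to1$ for each $j$. Dominated convergence gives
\[
W_{2,n}(\mu,z_0)^2=(1-|w_0|^{-2})\,|F_n(w_0)|^{-2}(1+o(1)).
\]
For $z_0=\infty$ this holds with no error term. Now \eqref{eq:W} and \eqref{eq:W2} follow from \eqref{eq:strong}--\eqref{eq:rel}. Formula \eqref{eq:toep} follows from \eqref{eq:mom} with $P_n=p_{n+j}$, because $F_{n+j}E_n\to1$.

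If the Szeg\H o condition fails, apply \eqref{eq:W} to $\mu+\varepsilon\omega\ge\mu$. This gives
\[
\limsup_{n\to\infty}W_{2,n}(\mu,z_0)^2\le C_0\,|R_h(z_0)|\exp\int\log(f+\varepsilon)\,d\omega_{z_0},
\]
and the right-hand side tends to $0$ as $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
The injective maps form a $G_\delta$ subset of $C([0,1],\bbC)$, and hence a Baire space. Let $O_k$ be the set of injective $\gamma$ for which there are $n>k$ and a finitely supported probability measure $\sigma_k$ on $\Gamma=\gamma([0,1])$ with
\begin{equation}\label{eq:Ok}
\lambda_n(\omega+4^{-k}\sigma_k,\infty)>1.01\,\lambda_n(\omega,\infty).
\end{equation}
If continua converge to a continuum in the Hausdorff metric, their Green functions converge locally uniformly in $\bbC$, by the kernel theorem and \eqref{eq:range}. So their harmonic measures converge weakly. For fixed $n$ and $M$, it follows that $\lambda_n(\omega,\infty)$ and $\Lambda_n(K,M)$ are continuous in $K$. The left side of \eqref{eq:Ok} is also continuous when $\sigma_k$ varies weakly. Moving the atoms with the parametrization, we see that $O_k$ is open.

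To see that $O_k$ is dense, fix $\gamma$ and $\delta>0$. Call a closed Jordan region a \emph{ribbon} if it is the image of $[0,1]\times[-1,1]$ under an injective continuous map $e$ with $|e(s,y)-\gamma(s)|<\delta$ for all $s,y$. Ribbons exist by the Schoenflies theorem. By Rad\'o's theorem \cite[Chapter 2]{Pom92}, uniform convergence of Jordan curves implies uniform convergence of their normalized Riemann maps on the closed disc. So every Jordan curve close enough to the boundary of a ribbon again bounds a ribbon. Lemma \ref{lem:curve} therefore gives a ribbon $K$ and $n>k$ with
\[
\Lambda_n(K,2^k)>1.01\,\lambda_n(\omega,\infty).
\]
The arcs $s\mapsto e(s,\sin js)$ are within $\delta$ of $\gamma$, and their images converge to $K$ in the Hausdorff metric as $j\to\infty$. So one of them, $\Gamma$, satisfies the same inequality. By the minimax theorem,
\[
\Lambda_n(\Gamma,2^k)=\inf_P\max_{\sigma}\int|P|^2d(\omega+4^{-k}\sigma)=\max_\sigma\lambda_n(\omega+4^{-k}\sigma,\infty),
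\]
where $\sigma$ runs over the probability measures on $\Gamma$. Finitely supported measures are weakly dense, so \eqref{eq:Ok} holds for one of them. Thus $O_k$ is dense.

Let $\gamma\in\bigcap_kO_k$. Since $\lambda_n$ is monotone in the measure, $\sigma=\sum_k4^{-k}\sigma_k$ satisfies
\[
\limsup_{n\to\infty}\frac{\lambda_n(\omega+\sigma,\infty)}{\lambda_n(\omega,\infty)}\ge1.01 .
\]
Finally, $\supp\omega=\Gamma$, so each $\sigma_k$ in \eqref{eq:Ok} can be replaced by a probability measure of the form $v_k\,d\omega$. For $v=1+\sum_{k\ge4}4^{-k}v_k$ the corresponding upper limit is again at least $1.01$, while $\exp\int\log v\,d\omega\le\int v\,d\omega<1.01$.
\end{proof}

\end{document}
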